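\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{enumerate}
\usepackage{mathrsfs}
\usepackage{amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}

\renewenvironment{proof}{{\noindent \bfseries Proof.}}{\qed \\}

\begin{document}

\title[Differential Transcendence and Node Polynomials]{Differential Transcendence of the\\Generating Function of Node Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The G\"ottsche--Yau--Zaslow formula counts nodal curves in a linear system $|\mathscr{L}|$ on a smooth projective surface $S$ in terms of quasimodular forms and two further universal power series, $B_{1}$ and $B_{2}.$ We prove that neither series satisfies an algebraic differential equation, even if arbitrary meromorphic functions on the upper half-plane are allowed as coefficients. In particular, they cannot be expressed by modular, quasimodular or mock modular forms. We also show that $B_{1}$ and $B_{2}$ are linked by an explicit differential equation of order one, and by no other differential relation. It follows that the generating function of the node polynomials is differentially algebraic if and only if $\mathscr{K}_{S}^{2} = \mathscr{L}\mathscr{K}_{S} = 0.$
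\end{abstract}

\maketitle

\tableofcontents

\section{Introduction: Background and main results}
Let $S$ be a smooth, irreducible projective surface over $\mathbb{C},$ and let $\mathscr{L}$ be a line bundle on $S.$ A classical question asks for the number of curves in $|\mathscr{L}|$ which have $r$ nodes and pass through $\dim|\mathscr{L}|-r$ general points. G\"ottsche \cite{Got} predicted that, for sufficiently ample $\mathscr{L},$ the answer is a universal polynomial $Z_{r}$ in the Chern numbers
\begin{displaymath}
\partial := \mathscr{L}^{2}, \qquad k := \mathscr{L}\mathscr{K}_{S}, \qquad s := \mathscr{K}_{S}^{2}, \qquad x := c_{2}(S).
\end{displaymath}
This is now a theorem of Tzeng \cite{Tzeng}. By Kool, Shende and Thomas \cite[Theorem 4.1]{KST}, it holds as soon as $\mathscr{L}$ is $r$-very ample. We collect these \textit{node polynomials} in the generating function
\begin{displaymath}
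\phi(S,\mathscr{L})(t) := \sum_{r \geq 0} Z_{r}(\partial,k,s,x)t^{r}.
\end{displaymath}
Its structure is described by the G\"ottsche--Yau--Zaslow formula.

\begin{theorem}
\emph{(Tzeng, \cite[Theorem 1.2]{Tzeng}.)}
Put $q = e^{2\pi i\tau}$ and $D = q\frac{d}{dq}.$ Let $G_{2} = -\frac{1}{24} + \sum_{n \geq 1}\sigma(n)q^{n},$ where $\sigma(n)$ is the sum of the divisors of $n,$ and let $\Delta = q\prod_{n \geq 1}(1-q^{n})^{24}.$ There are universal series $B_{1},B_{2} \in 1+q\mathbb{Q}[[q]]$ such that
\begin{equation}
\label{gyz}
\phi(S,\mathscr{L})(DG_{2}) = \frac{(DG_{2}/q)^{\chi(\mathscr{L})}\,B_{1}^{s}\,B_{2}^{k}}{(\Delta\, D^{2}G_{2}/q^{2})^{\chi(\mathscr{O}_{S})/2}}.
\end{equation}
\end{theorem}

On $K3$ and Abelian surfaces, treated by Bryan and Leung \cite{BL1,BL2}, we have $k=s=0$ and only quasimodular forms remain. It is natural to ask whether $B_{1}$ and $B_{2}$ are of a similar nature. G\"ottsche computed their first terms from the Caporaso--Harris recursion \cite[Remark 2.5]{Got}:
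\begin{equation}
\label{expansions}
\begin{aligned}
B_{1} &= 1-q-5q^{2}+39q^{3}-345q^{4}+\ldots,\\
B_{2} &= 1+5q+2q^{2}+35q^{3}-140q^{4}+\ldots.
\end{aligned}
\end{equation}
Qviller \cite{Qvi} wrote $\log\phi = \sum a_{i}t^{i}/i!,$ with $a_{i}$ linear in the Chern numbers, and derived from (\ref{gyz}) a recursion for the $\partial$-term of $a_{i}.$ The $k$- and $s$-terms involve $B_{2}$ and $B_{1},$ and are not accessible in this way. Following work of Block--Colley--Kennedy \cite{BCK} on long-edge graphs, Liu and Osserman \cite{LO} expressed the coefficients of both series as sums over graphs. G\"ottsche and Kikwai \cite{GK} pointed out that the series could be recovered from counts of curves with a point of high multiplicity. The problem of identifying them is discussed in Kleiman's survey \cite{Kle}, and they still figure as unknown series in the recent account \cite{BD}.

We show that no identification in terms of modular objects is possible, and we determine all differential relations between the two series. Both converge for small $q$ (Proposition \ref{B_from_chain}), so we view them as holomorphic functions for $\operatorname{Im}\tau \gg 0.$ Let $\mathscr{M}$ be the field of \textit{all} meromorphic functions on the upper half-plane $\mathbb{H}.$

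\begin{theorem}
\label{main}
The series $B_{1}$ and $B_{2}$ have the following properties.
\begin{enumerate}[(1)]
\item They satisfy the differential equation
\begin{equation}
\label{ode}
8\,\frac{DB_{1}}{B_{1}} = \frac{D^{3}G_{2}}{D^{2}G_{2}} - \left(1+2\,\frac{DB_{2}}{B_{2}}\right)^{2}.
\end{equation}
\item There is no other relation: the functions $B_{1},B_{2},DB_{2},D^{2}B_{2},\ldots$ are algebraically independent over $\mathscr{M}.$
\item If $(k,s) \neq (0,0),$ then $B_{1}^{s}B_{2}^{k}$ satisfies no non-trivial algebraic differential equation with coefficients in $\mathscr{M}.$
\end{enumerate}
\end{theorem}

The field $\mathscr{M}$ contains every $q$-series which converges in the unit disc. This includes quasimodular and mock modular forms of all weights and levels, and their Eichler integrals. Thus neither $B_{1}$ nor $B_{2}$ can be obtained from such series by finitely many algebraic operations, derivatives, primitives, exponentials and logarithms, or by solving algebraic differential equations. For the enumerative problem itself we get a dichotomy.

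\begin{theorem}
\label{dichotomy}
The series $\phi(S,\mathscr{L})(t)$ satisfies a non-trivial algebraic differential equation over $\mathbb{C}(t)$ if and only if $\mathscr{K}_{S}^{2} = \mathscr{L}\mathscr{K}_{S} = 0.$ In particular, $\phi(\mathbb{P}^{2},\mathscr{O}(d))$ is differentially transcendental for every $d.$
\end{theorem}

\textbf{Structure of this article.} In Sec. 2, we use floor diagrams to express $B_{1}$ and $B_{2}$ through an infinite system of equations, and to write $\log B_{2}$ as the constant term of $\frac12\log f$ for an explicit function $f(z,\tau).$ In Sec. 3, we deduce Eqn. (\ref{ode}) from this system. In Sec. 4, we factor $f$ using theta functions and study the monodromy of its zeros as $\tau$ varies. In Sec. 5, we show that this monodromy gives $B_{2}$ too many branches for a differential equation to hold.\\

\textbf{Conventions and notations.} From now on $t = DG_{2} = q+6q^{2}+\ldots,$ so that power series in $t$ and in $q$ are interchangeable. We put
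\begin{displaymath}
m := D\log B_{2}, \qquad g := G_{2}+\tfrac{1}{24} = -D\log\prod_{l \geq 1}(1-q^{l}).
\end{displaymath}
A prime denotes $d/dv$ on functions of $v,$ and $z\,d/dz$ on functions of $z.$ Square brackets denote extraction of a coefficient. A function $F$ is \textit{differentially algebraic} over a differential field if $F$ and its derivatives generate an extension of finite transcendence degree. This is equivalent to $F$ satisfying a non-trivial algebraic differential equation. Otherwise $F$ is \textit{differentially transcendental}. The symbol $\blacksquare$ closes a definition or an example.

\section{Combinatorial approach to the universal series}

\begin{definition}
Let $b$ be a positive integer or $\infty,$ and introduce a variable $q_{i}$ for each integer $0 \leq i \leq b.$ An \textit{elevator} is a pair $(I,w),$ where $I$ is a finite, non-empty interval of such integers and $w$ is a positive integer, called the weight. We require $w=1$ if $I$ contains $0$ or $b.$ Put
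\begin{equation}
\label{def_h}
h_{i} := \sum_{(I,w),\ i \in I} w^{2}\prod_{j \in I}q_{j}^{w}, \qquad z_{j} := q_{0}q_{1}\cdots q_{j-1} \quad (j \geq 1).
\end{equation}
\hfill $\blacksquare$
\end{definition}

Since $h_{i}-q_{i}$ has only terms of degree at least two, the system
\begin{equation}
\label{system}
h_{i} = t \quad \textnormal{for all } i
\end{equation}
has a unique solution in power series $q_{i} = t+O(t^{2}).$ The analogous system indexed by all of $\mathbb{Z},$ with no restriction on the weights, has the solution $q_{i}=q,$ because $\sum_{w,l \geq 1} w^{2}lq^{wl} = DG_{2}.$

\begin{lemma}
\label{locality}
Consider the solution of \emph{(\ref{system})}.
\begin{enumerate}[(1)]
\item The coefficient $[t^{\nu}]q_{i}$ depends only on $\min(i,\nu)$ and $\min(b-i,\nu).$ If both are equal to $\nu,$ it is $[t^{\nu}]q.$
\item For $b = \infty,$ the $q_{i}$ converge in a common disc, and there is a constant $C$ such that $|q_{i}/q-1| \leq (C|q|)^{\max(1,i)}$ for all $i$ and all small $q.$
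\end{enumerate}
\end{lemma}

\begin{proof}
Write $q_{i} = t-(h_{i}-q_{i}).$ A monomial of degree $\mu \geq 2$ in $h_{i}$ involves only the $q_{j}$ with $|j-i| < \mu.$ It contributes to $[t^{\nu}]q_{i}$ only through their coefficients of order at most $\nu-\mu+1.$ By induction on $\nu,$ only indices at distance less than $\nu$ from $i$ enter into $[t^{\nu}]q_{i}.$ This gives (1).

The coefficients of the degree $\mu$ part of $h_{i}$ have sum at most $\mu\sigma(\mu).$ Hence every $q_{i}$ is majorized by the convergent solution $y(t)$ of $y = t+\sum_{\mu \geq 2}\mu\sigma(\mu)y^{\mu}.$ The functions $q_{i}/q-1$ are therefore uniformly bounded in a disc. By (1) they vanish to order at least $\max(1,i),$ and the Schwarz lemma gives (2).
\end{proof}

For integers $0 \leq n < \min(a,b),$ consider the lattice polygon obtained from $[0,a] \times [0,b]$ by cutting off the triangle with vertices $(0,0),(n,0),(0,n).$ For $n=0,$ it defines the bundle $\mathscr{O}(a,b)$ on $\mathbb{P}^{1} \times \mathbb{P}^{1}.$ For $n>0,$ it defines $\mathscr{O}(a,b)(-nE)$ on the blow-up at one point. Let $\phi_{a,b,n}$ be the corresponding generating function. Then (\ref{gyz}) reads
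\begin{equation}
\label{gyz_toric}
\phi_{a,b,n} = (t/q)^{(a+1)(b+1)-\binom{n+1}{2}}\,B_{1}^{s}\,B_{2}^{\,n-2a-2b}\,(\Delta\, Dt/q^{2})^{-1/2},
\end{equation}
where $s=8$ for $n=0$ and $s=7$ for $n>0.$

\begin{proposition}
\label{floor}
Fix $N \geq 1.$ Suppose that $n=0$ or $n \geq N,$ and that $b \geq n+N$ is finite. Then for all sufficiently large $a,$
\begin{equation}
\label{saddle}
\phi_{a,b,n} \equiv t^{-\binom{n+1}{2}}\,e_{n}(z_{1},\ldots,z_{b})\,J_{b}^{-1}\prod_{i=0}^{b}(t/q_{i})^{a+1} \pmod{t^{N}}.
\end{equation}
Here $e_{n}$ is the $n$th elementary symmetric polynomial, $J_{b} := \det(\partial h_{i}/\partial q_{j}),$ and the right-hand side is evaluated at the solution of \emph{(\ref{system})}.
\end{proposition}

\begin{proof}
All edges of the polygon have lattice length at least $N,$ so the bundle is $N$-very ample \cite{DR}. For $r<N,$ the coefficient $[t^{r}]\phi_{a,b,n}$ is therefore a Severi degree. By the theorem of Brugall\'e--Mikhalkin \cite{BM}, in the form \cite[Theorem 2.7]{AB} (see also \cite[\S 2]{LO}), it is a weighted count of marked floor diagrams.

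For our polygon, such a diagram has floors $1,\ldots,b,$ which separate gaps $0,\ldots,b.$ It consists of the following data:
\begin{enumerate}[(a)]
\item a subset $F \subset \{1,\ldots,b\}$ with $n$ elements, recording the floors which carry the direction of the slanted edge;
\item for each gap $i,$ a finite sequence of elevators containing $i,$ namely those whose marked point lies in this gap, listed in the order of their marked points.
\end{enumerate}
For every $i,$ the total weight of all listed elevators containing $i$ must be $a-\#\{j \in F : j>i\}.$ The multiplicity of the diagram is the product of the squared weights. Every floor and every elevator carries one point condition, so the number of nodes is $a(b+1)-\binom{n+1}{2}$ minus the number of elevators. An elevator with $I=[0,b]$ forces at least $b \geq N$ nodes, so it does not matter that we allow it.

Since $\prod_{j \in F}z_{j} = \prod_{i}q_{i}^{\#\{j \in F :\, j>i\}},$ we obtain
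\begin{displaymath}
\phi_{a,b,n} \equiv t^{a(b+1)-\binom{n+1}{2}}\,[q_{0}^{a}\cdots q_{b}^{a}]\ \frac{e_{n}(z_{1},\ldots,z_{b})}{\prod_{i}(1-h_{i}/t)} \pmod{t^{N}}.
\end{displaymath}
Substitute $q_{i} = ty_{i}.$ Then $h_{i}/t = y_{i}+O(t),$ and $t^{-\binom{n+1}{2}}e_{n}$ is a polynomial in $t$ and the $y_{i}.$ Each coefficient in $t$ of $t^{-\binom{n+1}{2}}e_{n}/\prod(1-h_{i}/t)$ is a polynomial divided by powers of the $1-y_{i}.$ For large $a,$ we can therefore extract $[y_{0}^{a}\cdots y_{b}^{a}]$ from the first $N$ of them by moving each contour from $y_{i}=0$ to $y_{i}=1,$ with no contribution from infinity. This gives
\begin{displaymath}
\phi_{a,b,n} \equiv \frac{1}{(2\pi i)^{b+1}}\oint_{|y_{j}-1|=1/2}\frac{t^{-\binom{n+1}{2}}e_{n}\ dy_{0}\cdots dy_{b}}{\prod_{j}y_{j}^{a+1}(h_{j}/t-1)} \pmod{t^{N}}.
\end{displaymath}
For small $t,$ this integral is the local residue at the unique common zero of the functions $h_{j}/t-1$ near $(1,\ldots,1),$ as in Good's inversion formula \cite{Good}. That zero is simple, with Jacobian $J_{b},$ and (\ref{saddle}) follows.
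\end{proof}

Define
\begin{equation}
\label{def_f}
f(z,\tau) := \sum_{w,l \geq 1}w^{3}q^{wl-1}\sum_{|j|<l}(l-|j|)z^{j} = 1+(z+10+z^{-1})q+\ldots.
\end{equation}

\begin{proposition}
\label{B_from_chain}
The series $B_{1}$ and $B_{2}$ converge for small $q,$ and
\begin{equation}
\label{constant_term}
2\log B_{2} = [z^{0}]\log f(z,\tau).
\end{equation}
Moreover, for the solution of \emph{(\ref{system})} with $b=\infty,$
\begin{equation}
\label{limits}
\lim_{n \to \infty}\frac{z_{n}}{q^{n}} = B_{2}, \qquad \prod_{n \geq 1}\frac{z_{n}}{B_{2}q^{n}} = \frac{1}{B_{1}}\prod_{l \geq 1}(1-q^{l}).
\end{equation}
In \emph{(\ref{limits})}, the convergence is exponentially fast and uniform for small $q.$
\end{proposition}

\begin{proof}
Take $n=0.$ The logarithms of the right-hand sides of (\ref{gyz_toric}) and (\ref{saddle}) are affine functions of $a.$ They agree modulo $t^{N}$ for large $a,$ hence also for $a=-1.$ Comparing $b$ and $b+1,$ we get
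\begin{displaymath}
J_{b+1}/J_{b} \equiv B_{2}^{2} \pmod{t^{N}}.
\end{displaymath}
Write $(\partial h_{i}/\partial q_{j}) = 1+K,$ so that $\log J_{b} = \operatorname{tr}\log(1+K).$ The entry $K_{ij}$ is divisible by $t^{\max(1,|i-j|)}.$ By Lemma \ref{locality}, the $i$th diagonal entry of $\log(1+K)$ modulo $t^{N}$ depends only on $\min(i,3N)$ and $\min(b-i,3N).$ For $b \geq 6N,$ passing from $b$ to $b+1$ thus adds a single diagonal entry, which may be computed in the system indexed by $\mathbb{Z}.$ In that system $q_{i}=q,$ and $\partial h_{i}/\partial q_{j} = [z^{j-i}]f,$ since $l-|j-i|$ intervals of length $l>|j-i|$ contain both $i$ and $j.$ The diagonal entries of the logarithm of this matrix are $[z^{0}]\log f.$ This proves (\ref{constant_term}).

Now take $n \geq 2N$ and $b \geq n+2N,$ and divide $\phi_{a,b,n}$ by $\phi_{a,b,0}.$ From (\ref{gyz_toric}) and (\ref{saddle}),
\begin{displaymath}
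q^{-\binom{n+1}{2}}e_{n}(z_{1},\ldots,z_{b}) \equiv B_{2}^{n}/B_{1} \pmod{q^{N}}.
\end{displaymath}
A subset $\{j_{1}<\ldots<j_{n}\}$ corresponds to the partition $\lambda$ with parts $j_{i}-i.$ The quotient $\prod z_{j_{i}}/z_{i}$ is a monomial of degree $|\lambda|$ in the $q_{l}$ with $|l-n|<|\lambda|.$ By Lemma \ref{locality},
\begin{displaymath}
e_{n}(z_{1},\ldots,z_{b})/(z_{1}\cdots z_{n}) \equiv \sum_{\lambda}q^{|\lambda|} = \prod_{l \geq 1}(1-q^{l})^{-1} \pmod{q^{N}}.
\end{displaymath}
By the same lemma, the series $z_{j}/q^{j}$ with $j \leq n$ do not change modulo $q^{N}$ when $b$ is replaced by $\infty.$ This proves the second formula of (\ref{limits}) in the $q$-adic topology, and the first follows from it. Finally, $z_{n}/q^{n} = \prod_{i<n}(q_{i}/q),$ so the assertions on convergence follow from Lemma \ref{locality} (2).
\end{proof}

\section{The differential equation linking $B_{1}$ and $B_{2}$}

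We begin with some classical functions attached to the lattice $\Lambda := 2\pi i(\mathbb{Z}+\tau\mathbb{Z}).$ The logarithmic derivative of the odd Jacobi theta function is
\begin{displaymath}
\zeta(v) := \frac{1}{2}\,\frac{e^{v}+1}{e^{v}-1}-\sum_{j \geq 1}\left(\frac{q^{j}e^{v}}{1-q^{j}e^{v}}-\frac{q^{j}e^{-v}}{1-q^{j}e^{-v}}\right) = \frac{1}{v}-2G_{2}v+O(v^{3}).
\end{displaymath}
It is odd, has period $2\pi i,$ and satisfies $\zeta(v+2\pi i\tau) = \zeta(v)-1.$ Put
\begin{displaymath}
p(z) := \frac{z}{(1-z)^{2}} = p(z^{-1}), \qquad P(v) := -\zeta'(v) = \sum_{j \in \mathbb{Z}}p(q^{-j}e^{v}) = \wp(v)+2G_{2}.
\end{displaymath}
Termwise differentiation and the heat equation give two expressions for $D\zeta$:
\begin{equation}
\label{heat}
D\zeta = \sum_{j \in \mathbb{Z}}j\,p(q^{-j}e^{v}) = \zeta\zeta'+\tfrac{1}{2}\zeta''.
\end{equation}
By Ramanujan's identities, the Weierstrass equation takes the form
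\begin{equation}
\label{weierstrass}
P'^{2} = 4P^{3}+\alpha P^{2}+\beta P+\gamma, \qquad \alpha = -24G_{2},\quad \beta = -24t,\quad \gamma = -4Dt.
\end{equation}
Chazy's equation $D^{3}G_{2} = -24G_{2}D^{2}G_{2}+36(DG_{2})^{2}$ says that
\begin{equation}
\label{kappa}
\kappa := \frac{\alpha}{8}-\frac{\beta^{2}}{32\gamma} = \frac{D^{3}G_{2}}{8D^{2}G_{2}}.
\end{equation}

For the rest of this section, $b=\infty,$ the $z_{n}$ are given by the solution of (\ref{system}), and $q \neq 0$ is small. Put $\xi_{n} := D\log z_{n}.$ By (\ref{limits}) and Cauchy's estimates, $\xi_{n}-n-m$ tends to zero exponentially fast. Define meromorphic functions on $\mathbb{C}^{*}$ by
\begin{displaymath}
u(z) := z+\sum_{j \geq 1}p(z/z_{j}), \qquad A(z) := \sum_{j \geq 1}\xi_{j}\,p(z/z_{j}), \qquad \Phi(z) := \sum_{j \geq 1}\frac{\xi_{j}z_{j}}{z-z_{j}}.
\end{displaymath}
Then $\Phi' = -A.$ Since $\sum z_{j} = h_{0} = t,$ we have, as $z \to \infty,$
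\begin{equation}
\label{infinity}
u = z+O(z^{-1}), \qquad A = Dt \cdot z^{-1}+O(z^{-2}), \qquad \Phi = O(z^{-1}).
\end{equation}

For large $n,$ these functions are described near $z_{n}$ by $\zeta$ and $P.$ Put $X := \xi_{n}-\zeta(v).$ As $n \to \infty,$
\begin{equation}
\label{bulk}
u(z_{n}e^{v}) - P \to 0, \qquad A(z_{n}e^{v}) - \left(XP-\tfrac{1}{2}P'\right) \to 0,
\end{equation}
exponentially fast and locally uniformly for $v \notin \Lambda.$ Indeed, the terms of index $n+j$ with $|j|>n/2$ have an exponentially small sum. In the others we may replace $z_{n+j}/z_{n}$ by $q^{j}$ and $\xi_{n+j}$ by $\xi_{n}+j.$ It remains to note that $\xi_{n}P+D\zeta = XP-\frac{1}{2}P'$ by (\ref{heat}).

\begin{lemma}
\label{first_integral}
We have
\begin{equation}
\label{quadratic}
AA''-\tfrac{1}{2}A'^{2}-4uA^{2}+12G_{2}A^{2} = -4Dt \cdot \Phi.
\end{equation}
\end{lemma}

\begin{proof}
We have $p'(z) = \sum_{w} w^{2}z^{w}$ for $|z|<1,$ and $p'(z^{-1}) = -p'(z).$ Hence (\ref{def_h}) gives
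\begin{equation}
\label{equilibrium}
h_{n-1}-h_{n} = z_{n}+\sum_{j \neq n}p'(z_{n}/z_{j}) \qquad (n \geq 1).
\end{equation}
The left-hand side vanishes by (\ref{system}), and the right-hand side is $[v^{1}]u(z_{n}e^{v}).$ So there are expansions
\begin{align*}
u(z_{n}e^{v}) &= v^{-2}+u_{0}+u_{2}v^{2}+u_{3}v^{3}+\ldots,\\
A(z_{n}e^{v}) &= \xi_{n}v^{-2}+c_{0}+c_{1}v+c_{2}v^{2}+\ldots,
\end{align*}
with coefficients depending on $n.$

For a sequence $\omega = (\omega_{j})_{j \geq 1}$ of polynomial growth, put $A_{\omega} := \sum\omega_{j}\,p(z/z_{j}),$ and let $\delta_{\omega}$ be the derivative in the direction given by $\delta_{\omega}\log z_{j} = \omega_{j}.$ Differentiating (\ref{equilibrium}) yields
\begin{equation}
\label{linearized}
\begin{aligned}
\delta_{\omega}(h_{n-1}-h_{n}) &= z_{n}\omega_{n}+\sum_{j \neq n}p''(z_{n}/z_{j})(\omega_{n}-\omega_{j})\\
&= 2\left(u_{2}\omega_{n}-[v^{2}]A_{\omega}(z_{n}e^{v})\right).
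\end{aligned}
\end{equation}
For $\omega = \xi,$ the left-hand side is $Dt-Dt=0.$ Thus $c_{2} = u_{2}\xi_{n}.$

Now consider
\begin{displaymath}
\Psi := A'''-8uA'-4u'A+24G_{2}A'.
\end{displaymath}
Inserting the expansions and using $c_{2} = u_{2}\xi_{n},$ we find
\begin{equation}
\label{psi}
\Psi(z_{n}e^{v}) = 8\omega_{n}v^{-3}+\textnormal{const}-8u_{2}\omega_{n}v+O(v^{2}),
\end{equation}
where from now on $\omega_{n} := 2u_{0}\xi_{n}+c_{0}-6G_{2}\xi_{n}.$ By (\ref{bulk}), both $u_{0}-2G_{2}$ and $c_{0}-2G_{2}\xi_{n}$ tend to zero exponentially fast, so $\omega_{n} \to 0.$

By (\ref{psi}), the function $\Psi+4A_{\omega}'$ is holomorphic on $\mathbb{C}^{*}.$ It is $O(n)$ on the circles $|z| = |z_{n}||q|^{1/2},$ so its singularity at $0$ is removable. By (\ref{infinity}), it tends to $8Dt-4Dt$ at infinity. Hence
\begin{equation}
\label{liouville}
\Psi+4A_{\omega}' = 4Dt.
\end{equation}
The coefficient of $v$ in this identity at $z_{n}$ gives $[v^{2}]A_{\omega}(z_{n}e^{v}) = u_{2}\omega_{n}.$ So by (\ref{linearized}), the quantity
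\begin{displaymath}
\delta_{\omega}h_{i} = \sum_{j \geq 0}q_{j}\frac{\partial h_{i}}{\partial q_{j}}\,(\omega_{j+1}-\omega_{j}) \qquad (\omega_{0} := 0)
\end{displaymath}
is independent of $i.$ It tends to zero as $i \to \infty,$ since $\omega_{j} \to 0$ and the entries $q_{j}\,\partial h_{i}/\partial q_{j}$ decay exponentially in $|i-j|,$ uniformly in $i.$ It therefore vanishes. As an operator on bounded sequences, this matrix is $q$ times the identity plus an operator of norm $O(|q|^{2}),$ so it is invertible. We conclude that $\omega = 0.$

Thus $\Psi = 4Dt.$ The derivative of the left-hand side of (\ref{quadratic}) is $A\Psi = -4Dt \cdot \Phi',$ and both sides of (\ref{quadratic}) vanish at infinity by (\ref{infinity}).
\end{proof}

\begin{remark}
The vanishing of (\ref{equilibrium}) is the condition of Airault--McKean--Moser \cite{AMM} and Duistermaat--Gr\"unbaum \cite{DG} for the Schr\"odinger operator with potential $2u$ to have trivial local monodromy. The expression $\Psi$ comes from the Lenard recursion operator of the KdV hierarchy. This is the origin of the argument above, although it uses no result from that theory.
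\end{remark}

\begin{theorem}
\label{ode_theorem}
Eqn. \emph{(\ref{ode})} holds. That is, $D\log B_{1} = \kappa-\frac{1}{2}\left(m+\frac{1}{2}\right)^{2}.$
\end{theorem}

\begin{proof}
We evaluate (\ref{quadratic}) near $z_{n}$ for large $n.$ Put $Y := XP-\frac{1}{2}P'.$ From $X'=P$ and (\ref{weierstrass}),
\begin{displaymath}
Y' = XP'-2P^{2}-\tfrac{\alpha}{2}P-\tfrac{\beta}{4}, \qquad Y'' = X\left(6P^{2}+\alpha P+\tfrac{\beta}{2}\right)-\left(3P+\tfrac{\alpha}{2}\right)P'.
\end{displaymath}
Collecting powers of $X,$ we obtain the identity
\begin{displaymath}
YY''-\tfrac{1}{2}Y'^{2}-4PY^{2}-\tfrac{\alpha}{2}Y^{2} = \gamma\left(-\tfrac{1}{2}X^{2}+\tfrac{1}{2}P+\kappa\right).
\end{displaymath}
Here $-\alpha/2 = 12G_{2}$ and $\gamma = -4Dt \neq 0.$ The errors in (\ref{bulk}) are exponentially small, while $Y = O(n).$ So Lemma \ref{first_integral} gives
\begin{equation}
\label{phi_limit}
\Phi(z_{n}e^{v}) = -\tfrac{1}{2}X^{2}+\tfrac{1}{2}P+\kappa+o(1),
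\end{equation}
uniformly on a small circle around $v=0.$

We compare the coefficients of $v^{0}.$ On the right-hand side we get $-\frac{1}{2}\xi_{n}^{2}+3G_{2}+\kappa+o(1).$ Put $\Xi_{n} := \xi_{1}+\ldots+\xi_{n}.$ Separating the terms $j<n,$ $j=n$ and $j>n$ in the definition of $\Phi,$ we get on the left-hand side
\begin{displaymath}
-\Xi_{n-1}-\tfrac{1}{2}\xi_{n}+\sum_{l \geq 1}\frac{2lq^{l}}{1-q^{l}}+o(1) = -\Xi_{n}+\tfrac{1}{2}\xi_{n}+2g+o(1).
\end{displaymath}
Since $G_{2} = g-\frac{1}{24},$ it follows that $\Xi_{n} = \frac{1}{2}(\xi_{n}+\frac{1}{2})^{2}-g-\kappa+o(1).$ We may replace $\xi_{n}$ by $n+m$ in this expression, so
\begin{displaymath}
\sum_{n \geq 1}(\xi_{n}-n-m) = \tfrac{1}{2}\left(m+\tfrac{1}{2}\right)^{2}-g-\kappa.
\end{displaymath}
On the other hand, applying $D\log$ to the second formula of (\ref{limits}) shows that this sum is $-D\log B_{1}-g.$
\end{proof}

\begin{example}
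The expansion of $B_{2}$ in (\ref{expansions}) gives $m = 5q-21q^{2}+200q^{3}-1693q^{4}+\ldots,$ and we have $8\kappa = 1+12q-72q^{2}+768q^{3}-7368q^{4}+\ldots.$ The theorem yields
\begin{displaymath}
D\log B_{1} = -q-11q^{2}+101q^{3}-1295q^{4}+\ldots,
\end{displaymath}
in agreement with the expansion of $B_{1}$ in (\ref{expansions}). \hfill $\blacksquare$
\end{example}

\section{Critical points of theta functions and their monodromy}

The inner sum in (\ref{def_f}) equals $(2-z^{l}-z^{-l})/(2-z-z^{-1}).$ Summing over $l,$ we get
\begin{equation}
\label{lambert}
q(2-z-z^{-1})f = \sum_{w \geq 1}w^{3}\left(\frac{2q^{w}}{1-q^{w}}-\frac{q^{w}z}{1-q^{w}z}-\frac{q^{w}z^{-1}}{1-q^{w}z^{-1}}\right).
\end{equation}
Thus $f$ is meromorphic on $\mathbb{C}^{*} \times \mathbb{H}$ and invariant under $z \mapsto z^{-1}.$ It has simple poles, with non-zero residue, exactly at $z=q^{w}$ for $w \in \mathbb{Z}\setminus\{0\}.$ Its zeros form a closed analytic curve $\mathscr{Z} \subset \mathbb{C}^{*} \times \mathbb{H},$ which is also the zero set of the holomorphic function
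\begin{equation}
\label{f_tilde}
\widetilde{f} := f \cdot \prod_{w \geq 1}(1-q^{w}z)(1-q^{w}z^{-1}).
\end{equation}

The logarithmic derivatives of the four Jacobi theta functions are
\begin{align*}
\zeta_{0}(v) &:= \zeta(v), & \zeta_{2}(v) &:= \zeta(v+\pi i\tau)+\tfrac{1}{2},\\
\zeta_{1}(v) &:= \zeta(v+\pi i), & \zeta_{3}(v) &:= \zeta(v+\pi i+\pi i\tau)+\tfrac{1}{2}.
\end{align*}
Each is odd, has the same quasi-periodicity as $\zeta,$ and satisfies $D\zeta_{j} = \zeta_{j}\zeta_{j}'+\frac{1}{2}\zeta_{j}''.$ At a half-period $v_{0} \in \pi i(w\tau+\mathbb{Z}),$ exactly one of them has a pole, with residue $1.$ By oddness and quasi-periodicity, the other three take the value $-w/2$ there.

\begin{lemma}
\label{factorization}
For $z=e^{2v},$ we have $q(2-z-z^{-1})f = 4\,\zeta_{0}(v)\zeta_{1}(v)\zeta_{2}(v)\zeta_{3}(v).$
\end{lemma}

\begin{proof}
Translation by $\pi i$ permutes the four factors, so their product is a function of $z.$ At $v_{0} = \pi iw\tau$ with $w \neq 0,$ both sides have polar part $-\frac{1}{2}w^{3}/(v-v_{0}).$ The difference is therefore holomorphic on $\mathbb{C}^{*}.$ On the circles $|z| = |q|^{n+1/2},$ $n \in \mathbb{Z},$ quasi-periodicity gives
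\begin{equation}
\label{circles}
\zeta_{j}(v) = -n/2+O(1),
\end{equation}
and (\ref{lambert}) is $O(n^{4}).$ So the difference is constant. Both sides vanish at $z=1.$
\end{proof}

\begin{lemma}
\label{covering}
The projection $\mathscr{Z} \to \mathbb{H}$ has the following properties.
\begin{enumerate}[(1)]
\item It is an unramified covering over the complement of a closed discrete subset $\Sigma \subset \mathbb{H}.$
\item Suppose that $\zeta_{3}'(0)=0$ at $\tau=\tau_{*}.$ Then $(1,\tau_{*})$ is a smooth point of $\mathscr{Z}.$ A small loop around $\tau_{*}$ exchanges two zeros $z$ and $z^{-1}$ close to $1,$ and fixes all other zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
The estimate (\ref{circles}) is locally uniform in $\tau.$ Over a small disc in $\mathbb{H},$ the curve $\mathscr{Z}$ thus avoids the circles $|z| = |q|^{n+1/2}$ for large $|n|,$ and splits into a disjoint union of finite branched coverings. It remains to locate the multiple zeros of $f(\cdot,\tau).$

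For $i \neq j,$ the function $\zeta_{i}-\zeta_{j}$ is elliptic with two simple poles, so its only zeros are the two remaining half-periods. If $z=e^{2v} \neq 1$ is a zero of $f,$ then $v$ is not a half-period. Hence exactly one factor $\zeta_{j}$ vanishes at $v,$ and $z$ is a multiple zero if and only if $\zeta_{j}'(v)=0.$ At $z=1$ we have $qf(1,\tau) = -\zeta_{1}'(0)\zeta_{2}'(0)\zeta_{3}'(0).$ In either case, a multiple zero yields a point $v_{1},$ differing from $v$ by a half-period, such that
\begin{equation}
\label{critical}
P(v_{1})=0, \qquad 2\zeta(v_{1}) \in \mathbb{Z}.
\end{equation}
The even elliptic function $P$ has only the two zeros $\pm v_{1}$ modulo $\Lambda.$ Thus $\cos(4\pi\zeta(v_{1}))$ is a well-defined holomorphic function of $\tau \in \mathbb{H}.$ It is not constant: where $Dt \neq 0,$ Eqns. (\ref{heat}) and (\ref{weierstrass}) give
\begin{displaymath}
D\bigl(\zeta(v_{1}(\tau),\tau)\bigr) = -\tfrac{1}{2}P'(v_{1}), \qquad P'(v_{1})^{2} = -4Dt \neq 0.
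\end{displaymath}
So (\ref{critical}) holds only on a closed discrete set $\Sigma.$ This proves (1).

In the situation of (2), the half-period $\pi i(1+\tau)$ is a double zero of $P,$ and its only zero. Consequently $\zeta_{1}'(0),$ $\zeta_{2}'(0)$ and $\zeta_{3}'''(0)$ are non-zero, and all zeros $z \neq 1$ of $f(\cdot,\tau_{*})$ are simple. The heat equation gives $D(\zeta_{3}'(0)) = \frac{1}{2}\zeta_{3}'''(0) \neq 0$ at $\tau_{*}.$ Near $(1,\tau_{*}),$ the function $f$ is a unit times $\zeta_{3}(v)/v,$ which is even in $v.$ So $\mathscr{Z}$ has a local equation $\tau-\tau_{*} = cv^{2}+O(v^{4})$ with $c \neq 0,$ and (2) follows.
\end{proof}

Fix a base point $\tau_{0} \notin \Sigma$ with large imaginary part. Then $f(\cdot,\tau_{0})$ has no zeros on the unit circle.

\begin{definition}
A zero $z$ of $f(\cdot,\tau_{0})$ is \textit{reflectable} if the monodromy along some loop in $\mathbb{H}\setminus\Sigma$ exchanges $z$ and $z^{-1}$ and fixes all other zeros. \hfill $\blacksquare$
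\end{definition}

\begin{proposition}
\label{many}
There are infinitely many reflectable zeros.
\end{proposition}

\begin{proof}
Let $\tau_{*}$ be as in Lemma \ref{covering} (2), and let $\mathscr{Y}$ be the irreducible component of $\mathscr{Z}$ through $(1,\tau_{*}).$ It stays connected when the fibres over $\Sigma$ are removed. So any point of $\mathscr{Y}$ over $\tau_{0}$ can be transported to one of the two zeros which collide at $\tau_{*}.$ Transport commutes with $z \mapsto z^{-1}.$ Following this path, going around $\tau_{*}$ and returning, we see that every point of $\mathscr{Y}$ over $\tau_{0}$ is reflectable. As the projection $\mathscr{Y} \to \mathbb{H}$ is open, it suffices to prove the following: \textit{for every $M,$ we can choose $\tau_{*}$ so that some fibre of $\mathscr{Y}$ has at least $M$ points.}

We look for $\tau_{*}$ near the cusp $0.$ We have $\zeta_{3} = \theta'/\theta$ with $\theta(v) = \sum_{l \in \mathbb{Z}}e^{\pi il^{2}\tau+lv}.$ Put $\lambda = -1/\tau$ and $v = iy/\lambda.$ By Poisson summation,
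\begin{displaymath}
\theta = (-i\tau)^{-1/2}\,e^{iy^{2}/(4\pi\lambda)}\Bigl(1+2\sum_{l \geq 1}e^{\pi il^{2}\lambda}\cos ly\Bigr).
\end{displaymath}
So $\theta'(v)/v$ is a nowhere vanishing multiple of
\begin{displaymath}
H(y,\lambda) := 1+2\sum_{l \geq 1}e^{\pi il^{2}\lambda}\cos ly+4\pi i\lambda\sum_{l \geq 1}le^{\pi il^{2}\lambda}\,\frac{\sin ly}{y}.
\end{displaymath}
Let $\lambda_{n} := 2n+\frac{1}{2}+\frac{i}{\pi}\log(8\pi n),$ so that $e^{\pi i\lambda_{n}} = i/(8\pi n).$ As $n \to \infty,$
\begin{displaymath}
H(y,\lambda_{n}+\rho) \longrightarrow H_{\infty}(y,\rho) := 1-e^{\pi i\rho}\,\frac{\sin y}{y},
\end{displaymath}
uniformly on compact subsets of $\mathbb{C}^{2}.$

The curve $\Gamma := \{H_{\infty}=0\}$ contains $(0,0),$ and $\partial H_{\infty}/\partial\rho = -\pi i$ along it. It is the Riemann surface of $\log(y/\sin y)$ over $\mathbb{C}\setminus\{\pm\pi,\pm 2\pi,\ldots\}.$ It is connected, because a loop around $y=\pi$ changes this logarithm by $\pm 2\pi i.$ Choose $\rho_{1}$ with $|e^{\pi i\rho_{1}}|$ so large that $H_{\infty}(\cdot,\rho_{1})$ has distinct simple zeros $y_{1},\ldots,y_{M}$ close to $\pi,\ldots,M\pi.$ Join $(0,0)$ to each $(y_{j},\rho_{1})$ by a path in $\Gamma.$

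For large $n,$ the implicit function theorem deforms these paths, without changing their $y$-coordinates, into paths in the smooth locus of the curve $H(y,\lambda_{n}+\rho)=0.$ They start at a common point with $y=0.$ By Hurwitz's theorem, we can prolong them slightly so that they end at $M$ distinct points with $\rho=\rho_{1}.$ A small neighbourhood of these paths is a connected Riemann surface on which $v = iy/\lambda$ is close to $0.$ The zeros of $\theta$ are simple, so $\zeta_{3}(v)/v$ vanishes on this surface. By Lemma \ref{factorization}, the map
\begin{displaymath}
(y,\lambda) \longmapsto (z,\tau) = (e^{2iy/\lambda},-1/\lambda)
\end{displaymath}
sends it into a single irreducible component of $\mathscr{Z}.$ The starting point goes to a point $(1,\tau_{*})$ at which $\zeta_{3}'(0)=0.$ The end points go to $M$ distinct points of one fibre, as required.
\end{proof}

\section{Differential transcendence}

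We first give a general criterion, in terms of analytic continuation.

\begin{lemma}
\label{criterion}
Let $F,\ell_{1},\ell_{2},\ldots$ be holomorphic germs at $\tau_{0},$ with the $\ell_{j}$ linearly independent over $\mathbb{C}.$ Suppose that for every finite set $I$ of indices, $F+\sum_{j \in I}\ell_{j}$ is the analytic continuation of $F$ along some loop in $\mathbb{H}.$ Then $F$ is differentially transcendental over $\mathscr{M}.$
\end{lemma}

\begin{proof}
Fix $l \geq 0,$ and write $\mathbf{j}F := (F,DF,\ldots,D^{l}F).$ Suppose that $Q(\mathbf{j}F)=0$ for a polynomial $Q$ over $\mathscr{M}$ of degree $n \geq 1.$ The coefficients of $Q$ are single-valued on $\mathbb{H},$ so $Q$ also vanishes at $\mathbf{j}F+\sum_{j \in I}\mathbf{j}\ell_{j}$ for every finite set $I.$ Take the alternating sum of these equations over the subsets $I$ of $\{j_{1},\ldots,j_{n}\},$ where the $j_{i}$ are distinct. This gives
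\begin{displaymath}
Q^{*}(\mathbf{j}\ell_{j_{1}},\ldots,\mathbf{j}\ell_{j_{n}}) = 0,
\end{displaymath}
where $Q^{*}$ is the symmetric $n$-linear form associated with the degree $n$ part of $Q.$

Choose $n$ disjoint sets of $l+1$ indices. For each set, the Wronskian of the corresponding $\ell_{j}$ is non-zero, so the vectors $\mathbf{j}\ell_{j}$ form a basis over the field of meromorphic germs at $\tau_{0}.$ Letting $j_{i}$ run through the $i$th set, we get $Q^{*}=0.$ This is a contradiction.
\end{proof}

\begin{theorem}
\label{m_transcendental}
The function $m = D\log B_{2}$ is differentially transcendental over $\mathscr{M}.$
\end{theorem}

\begin{proof}
The logarithm of the product in (\ref{f_tilde}) has no constant term in $z.$ So (\ref{constant_term}) gives, near $\tau_{0},$
\begin{displaymath}
2m = \frac{1}{2\pi i}\oint_{|z|=1}\frac{D\widetilde{f}}{\widetilde{f}}\,\frac{dz}{z}.
\end{displaymath}
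At a simple zero $z(\tau)$ of $f,$ the integrand has residue $-D\log z(\tau).$

Let $\tau \notin \Sigma,$ and let $T$ be a set of zeros of $f(\cdot,\tau)$ which differs by finitely many elements from the set of zeros in the unit disc. Define
\begin{equation}
\label{branches}
2m_{T} := \frac{1}{2\pi i}\oint_{|z|=R}\frac{D\widetilde{f}}{\widetilde{f}}\,\frac{dz}{z}\ -\sum_{z \in T,\ |z|>R}D\log z\ +\sum_{z \notin T,\ |z|<R}D\log z.
\end{equation}
Here the circle $|z|=R$ contains no zero, and both sums are finite sums over zeros. By the residue theorem, $m_{T}$ does not depend on $R.$ When $T$ is transported along a path in $\mathbb{H}\setminus\Sigma,$ the finiteness condition on $T$ is preserved, and (\ref{branches}) varies holomorphically. At $\tau_{0}$ we have $m = m_{T_{0}},$ where $T_{0}$ is the set of zeros in the unit disc. Hence the continuation of $m$ along a loop is $m_{T},$ where $T$ is the image of $T_{0}$ under monodromy.

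By Proposition \ref{many}, the set $T_{0}$ contains infinitely many reflectable zeros $\eta_{1},\eta_{2},\ldots.$ View them as holomorphic germs, and put $\ell_{j} := D\log\eta_{j}.$ By (\ref{branches}), replacing an element $\eta_{j} \in T$ by $\eta_{j}^{-1} \notin T$ adds $\ell_{j}$ to $m_{T}.$ Composing the loops which reflect the $\eta_{j}$ for $j \in I,$ we therefore continue $m$ to
\begin{displaymath}
m+\sum_{j \in I}\ell_{j}.
\end{displaymath}

The germ $\eta_{j}$ is not constant, since it can be continued to $\eta_{j}^{-1} \neq \eta_{j}.$ So $\ell_{j} \neq 0.$ The loop reflecting $\eta_{j}$ changes the sign of $\ell_{j}$ and fixes every other $\ell_{i}.$ It follows that the $\ell_{j}$ are linearly independent over $\mathbb{C},$ and Lemma \ref{criterion} applies.
\end{proof}

We can now prove the results stated in the introduction.\\

\noindent\textbf{Proof of Theorem \ref{main}.} Part (1) is Theorem \ref{ode_theorem}. It gives
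\begin{equation}
\label{polynomial_in_m}
D\log(B_{1}^{s}B_{2}^{k}) = s\kappa-\tfrac{s}{2}\left(m+\tfrac{1}{2}\right)^{2}+km.
\end{equation}
If $(k,s) \neq (0,0),$ this is a non-constant polynomial in $m$ with coefficients in $\mathscr{M}.$ So $m$ is algebraic over the differential field generated by $B_{1}^{s}B_{2}^{k}$ over $\mathscr{M},$ and so are all its derivatives. By Theorem \ref{m_transcendental}, that field has infinite transcendence degree. This proves (3).

In particular, $B_{2},DB_{2},D^{2}B_{2},\ldots$ are algebraically independent over $\mathscr{M}.$ Let $\mathscr{F}$ be the field they generate over $\mathscr{M},$ and suppose that $B_{1}$ is algebraic over $\mathscr{F},$ of degree $n.$ Let $W \neq 0$ be the constant term of its monic minimal polynomial. Since $D\log B_{1} \in \mathscr{F},$ differentiating the minimal equation and using minimality gives
\begin{displaymath}
DW/W = n\,D\log B_{1} = n\kappa-\tfrac{n}{2}\left(DB_{2}/B_{2}+\tfrac{1}{2}\right)^{2}.
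\end{displaymath}
The right-hand side has degree two in $DB_{2}$ and involves no higher derivative. If $W \in \mathscr{M},$ the left-hand side lies in $\mathscr{M}.$ Otherwise, let $D^{l}B_{2}$ be the highest derivative occurring in $W,$ with $l \geq 0.$ Then the left-hand side has degree exactly one in $D^{l+1}B_{2}.$ Both cases are impossible, which proves (2). \qed\\

\noindent\textbf{Proof of Theorem \ref{dichotomy}.} Write $\phi = \phi(S,\mathscr{L})$ and $\mathscr{Q} := \mathbb{C}(G_{2},DG_{2},D^{2}G_{2}) \subset \mathscr{M}.$ By Chazy's equation, $\mathscr{Q}$ is stable under $D,$ and hence under $d/dt = (Dt)^{-1}D.$ Since $D\log\Delta = -24G_{2},$ Eqn. (\ref{gyz}) shows that
\begin{displaymath}
D\log\phi-D\log(B_{1}^{s}B_{2}^{k}) \in \mathscr{Q}.
\end{displaymath}
If $k=s=0,$ then $\mathscr{Q}(\phi)$ contains $t,$ is stable under $d/dt,$ and has transcendence degree at most four over $\mathbb{C}.$ So $\phi$ is differentially algebraic over $\mathbb{C}(t).$

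Conversely, suppose that $\phi$ is differentially algebraic over $\mathbb{C}(t).$ Then it is differentially algebraic over $\mathscr{M}$ with respect to $D,$ and so is $B_{1}^{s}B_{2}^{k}.$ By Theorem \ref{main} (3), we must have $k=s=0.$ For the projective plane, $s=9.$ \qed\\

\begin{remark}
The last proof applies to arbitrary values of $(\partial,k,s,x),$ whether or not they come from a surface. Consider the linear forms $a_{i}$ of \cite{Qvi}, defined by $\log\phi = \sum a_{i}t^{i}/i!.$ The exponential generating functions of their $\partial$- and $x$-coefficients are differentially algebraic, while those of their $k$- and $s$-coefficients are not. In particular, the latter two sequences satisfy no linear recursion with polynomial coefficients. For every fixed $d,$ the same holds for the sequence of node polynomials of $\mathbb{P}^{2}$ evaluated at $d.$
\end{remark}

\end{document}
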